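\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Brownian behaviour for parabolic flows]{Brownian behaviour of ergodic integrals for parabolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A50, 37A17, 60F05, 60F17; Secondary: 37C55.}
\keywords{parabolic flow, unipotent flow, quasi-periodic cocycle, lacunary product, central limit theorem, invariance principle, time change}

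\begin{document}

\begin{abstract}
We show that a parabolic system can satisfy the classical central limit theorem. We construct real-analytic, volume preserving, uniquely ergodic flows and diffeomorphisms whose derivative grows like $t^2$, as for the horocycle flow, and for which every smooth observable satisfies Donsker's invariance principle, with a variance that is generically positive. They are arbitrarily small perturbations of a unipotent flow. A time change gives a mixing example.
\end{abstract}

\maketitle
\tableofcontents

\section*{\bf Introduction}

A smooth flow is called parabolic when nearby orbits separate at a polynomial speed. The model is the horocycle flow of a compact hyperbolic surface, whose derivative at time $t$ has size $t^2$. This flow is mixing, but the Central Limit Theorem (CLT) fails for it \cite{FlFo03}, and the limit laws of its ergodic integrals found by A.~Bufetov and G.~Forni \cite{BuFo14} have compact support. Non-Gaussian laws also appear for translation flows \cite{Bu14} and for theta sums \cite{Mark99}. The failure of the CLT has thus been regarded as a feature which separates parabolic from hyperbolic dynamics (see for instance \cite{Bu17}).

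Following \cite{DDKN22}, we say that a volume preserving flow or diffeomorphism satisfies the \emph{classical CLT} if two conditions hold. For every smooth centered observable, the ergodic integral (or sum) up to time $T$, divided by $\sqrt T$, converges in law to a centered normal distribution. For at least one observable, the limit variance is not zero.

Zero entropy is no obstacle to this property. D.~Dolgopyat, C.~Dong, A.~Kanigowski and P.~N\'andori \cite{DDKN22} gave zero entropy examples of class $C^r$ for each finite $r$. Dolgopyat, B.~Fayad and Kanigowski \cite{DFK22} found a smooth flow with zero metric entropy, though with positive topological entropy. Recently M.~Colbrook and G.~Stepaniants \cite{CoSt26} obtained a real-analytic flow and diffeomorphism with zero topological entropy in dimension 5, together with the invariance principle.

None of these systems is parabolic. They are built from skew products whose fibre maps have derivatives growing faster than any power of the time. In \cite{CoSt26} this growth is stretched exponential, and the base flow has saddles. Closer to the parabolic setting, Gaussian limits were known for an extension of the horocycle flow with the normalization $T/(\ln T)^{1/4}$ \cite{DDKN22}, and for unipotent flows sampled at lacunary times \cite{BjGo20}. The question remained whether polynomial divergence of orbits is compatible with the classical CLT.

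Here we give a positive answer. \emph{There is a real-analytic volume preserving flow $(\Phi_t)$ on a closed manifold, with $\|D\Phi_t\|\asymp 1+t^2$ at every point, such that the flow and its time-one map are minimal, uniquely ergodic, and satisfy the classical CLT and the invariance principle} (Theorem \ref{main}). An analytic time change of this flow is moreover mixing, with derivative $O(t^3)$ (Theorem \ref{mixing}).

Section \ref{sec1} contains the two ingredients: fourth moment estimates along a unipotent flow, and the construction of quasi-periodic cocycles which grow arbitrarily slowly but spread the norms of vectors over many scales. In Section \ref{sec2} we combine them to get the limit theorems. The appendix proves the unique ergodicity of the unperturbed map. It also shows that, for a system with diffusive $L^2$ bounds, the $C^r$ norms of the iterates cannot all grow more slowly than every power of the time.

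The dimension of our examples is very large, and we have not tried to reduce it. The method does not decide whether an unperturbed unipotent flow can satisfy the classical CLT.

\vskip 6mm
\goodbreak
{\bf Preliminaries}

Put $m=130$ and $N=4m+3=523$, a prime number. Let $\mathcal D$ be a central division algebra of degree $N$ over $\Q$. Since $N$ is odd, $\mathcal D\otimes\R\simeq M_N(\R)$. The elements of reduced norm 1 in an order of $\mathcal D$ form a cocompact lattice $\Gamma$ in $G=\SL_N(\R)$. Let $\nu$ be the invariant probability measure on $Y=G/\Gamma$.

We use two commuting block diagonal subgroups of $G$. The group $L=\SL_4(\R)^m$ acts on the first $4m$ coordinates, and $H=\SL_2(\R)$ acts on the next two. Let $u_t=\exp(tU)\in L$ act by
$\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$
on each of the pairs of coordinates $\{2i-1,2i\}$, $1\le i\le 2m$.

Fix a Diophantine vector $\omega\in\R^2$, that is, $\operatorname{dist}(k\cdot\omega,\Z)\ge c|k|^{-\tau}$ for all $k\in\Z^2\setminus\{0\}$ and some $c,\tau>0$. The phase space is $M=\T^2\times Y$, with the volume $\mu=dx\times\nu$. Given a smooth map $a:\T^2\to\mathfrak{sl}_2(\R)=\operatorname{Lie}(H)$, define the cocycle $A_t(x)\in H$ by
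$$\frac d{dt}A_t(x)=a(x+t\omega)A_t(x),\qquad A_0(x)=I.$$
The vector field $V_a=\omega\cdot\partial_x+U+a(x)$ preserves $\mu$ and generates the flow
\begin{equation}\label{flow}
\Phi_t(x,y)=(x+t\omega,\ A_t(x)\,u_t\,y).
\end{equation}
Its time-one map is denoted by $F$ or $F_a$. For $a=0$, (\ref{flow}) is a unipotent flow on $(\R^2\times G)/(\Z^2\times\Gamma)$.

\vskip 3mm
{\it Notation}

We write $\br t=1+|t|$. The symbols $\E$ and $\Cov$ refer to $\nu$. The value of a constant $C$ need not be the same at each occurrence. For $W\in\operatorname{Lie}(G)$, we set $Wf(y)=\frac d{ds}f(e^{sW}y)|_{s=0}$, so that $W(f\circ g)=((\Ad(g)W)f)\circ g$.

For a smooth function $f$ on $Y$, let
$$\cN(f)=\max\|D_1\cdots D_mf\|_\infty,$$
where $D_i$ runs over the products of at most three elements of a fixed basis of the $i$-th factor $\mathfrak{sl}_4(\R)$ of $\operatorname{Lie}(L)$, the empty product included. For $g=(g_1,\dots,g_m)\in L$ we have
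\begin{equation}\label{norm}
\cN(ff')\le C\cN(f)\cN(f'),\qquad \cN(f\circ g)\le C\cN(f)\prod_{i=1}^m\|\Ad (g_i)\|^3 .
\end{equation}
Let $\cF$ be the class of smooth real functions with $\E f=0$ and $\cN(f)\le1$. As $H$ commutes with $L$, \emph{the class $\cF$ is invariant under $H$}.

For a real function $f$ on $M$, put $f^0(x,y)=f(x,y)-\E f(x,\cdot)$ and $S_nf=\sum_{j=0}^{n-1}f\circ F^j$. We say that $f$ satisfies the \emph{invariance principle} for $\Phi$, with variance $\sigma^2$, if the paths
$$t\in[0,1]\ \mapsto\ T^{-1/2}\int_0^{tT}f\circ\Phi_s\,ds$$
converge in law in $C([0,1])$, as $T\to\infty$, to $\sigma$ times a standard Brownian motion. For $F$, one takes the linear interpolation of $j/n\mapsto n^{-1/2}S_jf$.

\vskip 3mm
{\it The aim}

For a parabolic flow, consecutive blocks of an ergodic sum need not become independent. We will therefore group the terms in another way. Move the starting point $y$ by
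$\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)\in H$.
Then the point at time $j$ is moved by a unipotent element of size $|s|\,\|A_j(x)e_1\|^2$, where $e_1=(1,0)$. Suppose that these sizes, for $j<n$, are spread over many scales, and sort the times $j$ by scale. For a suitable range of $s$, the move leaves the lower groups almost unchanged and decorrelates the next one. The sums over the groups then behave like martingale differences.

The number of groups only has to tend to infinity, at no particular rate, so $A_t$ may grow very slowly. Only four moments are needed, and they are provided by $u_t$ alone.

\section{\bf Moment estimates and dispersion of cocycles}\label{sec1}

\subsection{\bf Bounds for the moments}

\

Recall the Howe--Moore theorem \cite{HoMo79}: $\Cov(f\circ g,f')\to0$ when $g\to\infty$ in $G$, for all $f,f'\in L^2(\nu)$. The convergence is uniform for $f,f'$ in a compact subset of $L^2(\nu)$.

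We also need a quantitative form, which is a special case of well-known bounds (cf.\ \cite{Oh02}). Call \emph{standard} a copy of $\SL_2(\R)$ in $G$ which acts on a pair of coordinates and fixes the other basis vectors.

\begin{lem}\label{two}
Let $g_1,\dots,g_q$ belong to standard copies of $\SL_2(\R)$ in $L$, attached to disjoint pairs of coordinates. For smooth $f,f'$,
$$|\Cov(f\circ (g_1\cdots g_q),f')|\le C\,\cN(f)\cN(f')\prod_{i=1}^q\|g_i\|^{-1/2}.$$
In particular,
\begin{equation}\label{twou}
|\Cov(f\circ u_t,f')|\le C\br t^{-m}\,\cN(f)\cN(f').
\end{equation}
\end{lem}

\begin{proof}
A standard copy $S$ lies in a subgroup $S\ltimes\R^2$ of $G$. By Howe--Moore, this $\R^2$ fixes no nonzero vector of the space $L^2_0(\nu)$ of centered functions. Hence the representation of $S$ on $L_0^2(\nu)$ is tempered \cite[Ch.~V, \S3.3]{HoTa92}. By \cite{CHH88}, if $v,v'\in L^2_0(\nu)$ are eigenvectors of $\mathrm{SO}(2)\subset S$ and $g\in S$, then
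$$|\langle v\circ g,v'\rangle|\le\Xi(g)\|v\|_2\|v'\|_2,$$
where the Harish-Chandra function satisfies $\Xi(g)\le C\|g\|^{-1/2}$.

Let $\Theta_i$ be the generator of $\mathrm{SO}(2)$ in the $i$-th copy and let $\pi_iv=v\circ g_i$. If $v=\sum v_k$ is the decomposition into eigenvectors of $\Theta_i$, then $\sum\|v_k\|_2\le C\|(1+\Theta_i)v\|_2$. So the operator $(1-\Theta_i)^{-1}\pi_i(1+\Theta_i)^{-1}$ has norm at most $C\|g_i\|^{-1/2}$ on $L_0^2(\nu)$. Operators coming from different copies commute. Taking the product, we get for centered $f,f'$
$$|\Cov(f\circ (g_1\cdots g_q),f')|\le C\prod_i\|g_i\|^{-1/2}\ \Big\|\prod_i(1+\Theta_i)f\Big\|_2\,\Big\|\prod_i(1+\Theta_i)f'\Big\|_2 .$$
Each factor $\SL_4(\R)$ contains at most two of the copies, so the last two norms are $O(\cN(f))$ and $O(\cN(f'))$. For (\ref{twou}), take $q=2m$.
\end{proof}

Next we bound the correlations of order four. Reducing the order by an average along a subgroup is a standard method (see \cite{BEG20} and the references there). Here we need a decay exponent larger than 2. We get it by averaging in $m$ commuting directions at once.

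\begin{lem}\label{four}
For $f_1,\dots,f_4\in\cF$ and $t_1\le t_2\le t_3\le t_4$,
$$\Big|\E\prod_{l=1}^4f_l\circ u_{t_l}\Big|\le C\br{t_2-t_1}^{-5/4}\br{t_4-t_3}^{-5/4}.$$
\end{lem}

\begin{proof}
For a real polynomial $P(z)=p_0+p_1z+p_2z^2$, let $W_i(P)$ be the element of the $i$-th factor $\mathfrak{sl}_4(\R)$ whose upper right $2\times2$ block is
$$\begin{pmatrix}-p_1/2&p_0\\-p_2&p_1/2\end{pmatrix}$$
and whose other three blocks vanish. All these matrices commute and have square zero. A direct computation gives
$$\Ad(u_t)W_i(P)=W_i(P(\cdot+t)).$$
The element $Z_i=W_i(1)$ is the elementary matrix in position $(1,4)$ of the $i$-th factor.

We first prove the bound $C\br{t_2-t_1}^{-5/2}$. We may assume that $t_1=0$ and $T:=t_2\ge1$. Take $P(z)=(1-z/t_3)(1-z/t_4)$ and write $W_i=W_i(P)$. On $[0,t_4]$ we have $|P'|\le2/T$ and $|P''|\le 2/T$. Hence
\begin{equation}\label{AdW}
\Ad(u_{t_l})W_i=P(t_l)Z_i+O(1/T),\qquad l=1,\dots,4,
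\end{equation}
with an error in the $i$-th factor. Here $P(t_1)=1$, $0\le P(t_2)\le1$ and $P(t_3)=P(t_4)=0$.

Put
$$v=f_1\cdot (f_2\circ u_T),\qquad v'=(f_3\circ u_{t_3})\cdot (f_4\circ u_{t_4}),\qquad \eps=T^{-1/13}.$$
The group $\R^m$ acts unitarily on $L^2(\nu)$ by composition with $e^{s\cdot W}$, where $s\cdot W=\sum s_iW_i$. Let $\Pi$ be the spectral projection of this action on the cube $[-\eps,\eps]^m$. Then
\begin{equation}\label{split}
|\E(vv')|\le\|\Pi v\|_2+\|(1-\Pi)v'\|_2 .
\end{equation}
By (\ref{AdW}), $\|W_i^3v'\|_\infty\le CT^{-3}$, so that
\begin{equation}\label{high}
\|(1-\Pi)v'\|_2\le\eps^{-3}\sum_i\|W_i^3v'\|_2\le CT^{-36/13}\le CT^{-5/2}.
\end{equation}

The average of the action over $[0,1/\eps]^m$ has a Fourier multiplier whose modulus is bounded below on $[-\eps,\eps]^m$, uniformly in $\eps$. Therefore
\begin{equation}\label{low}
\|\Pi v\|_2^2\le C\eps^m\int_{[-1/\eps,1/\eps]^m}\big|\E\big(v\cdot (v\circ e^{s\cdot W})\big)\big|\,ds .
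\end{equation}
The expectation in (\ref{low}) equals $\E(\xi_s\cdot(\zeta_s\circ u_T))$, where
$$\xi_s=f_1\cdot (f_1\circ e^{s\cdot W}),\qquad \zeta_s=f_2\cdot (f_2\circ e^{\Ad(u_T)(s\cdot W)}).$$
The matrices $W_i$ and $\Ad(u_T)W_i$ are bounded and have square zero. So each component of the two exponentials has an adjoint of norm $O(\eps^{-2})$. By (\ref{norm}), $\cN(\xi_s)$ and $\cN(\zeta_s)$ are $O(\eps^{-6m})$. Since $|\zeta_s|\le1$, (\ref{twou}) gives
$$|\E(\xi_s\cdot(\zeta_s\circ u_T))|\le|\E\xi_s|+CT^{-m}\eps^{-12m}.$$
As $|s_i|\le T$, (\ref{AdW}) shows that $e^{s\cdot W}=b\,e^{s\cdot Z}$, with $b$ in a fixed compact subset of $L$. Lemma \ref{two}, applied to $f_1\circ b$ and $f_1$, gives $|\E\xi_s|\le C\prod_i\br{s_i}^{-1/2}$. Inserting these bounds in (\ref{low}), we obtain
$$\|\Pi v\|_2^2\le C(\eps^{m/2}+T^{-m}\eps^{-12m})=C(T^{-5}+T^{-10}).$$
With (\ref{split}) and (\ref{high}), this proves the bound $C\br{t_2-t_1}^{-5/2}$.

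The same argument, with the polynomial which vanishes at $t_1,t_2$ and equals 1 at $t_4$, gives the bound $C\br{t_4-t_3}^{-5/2}$. We take the geometric mean of the two.
\end{proof}

An \emph{admissible sum} of length $n$ with support $I\subset\{0,\dots,n-1\}$ is a function
$$X=n^{-1/2}\sum_{j\in I}f_j\circ u_j,\qquad f_j\in\cF.$$
If $X$ is admissible and $h\in H$, then $X\circ h$ is admissible.

\begin{prop}\label{moments}
There are a constant $C$ and a sequence $\delta_n\to0$ such that, for all admissible sums $X,X'$ of length $n$, where $X$ has support $I$,
\begin{gather}
\|X\|_4\le C(|I|/n)^{1/2},\label{L4}\\
|\Cov(X^2,X'^2)-2(\E XX')^2|\le\delta_n.\label{wick}
\end{gather}
\end{prop}

\begin{proof}
For a quadruple of times arranged as $j_1\le j_2\le j_3\le j_4$, write $p,b,q$ for the three successive gaps. Expand $X^4$, apply Lemma \ref{four} and sum over $j_1,j_3\in I$ and $p,q\ge0$. This gives $\E X^4\le C|I|^2/n^2$, which is (\ref{L4}).

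The difference in (\ref{wick}) is $n^{-2}$ times a sum, over quadruples of times, of the cumulants
$$\kappa=\E(v_1v_2v_3v_4)-\E(v_1v_2)\E(v_3v_4)-\E(v_1v_3)\E(v_2v_4)-\E(v_1v_4)\E(v_2v_3).$$
Here $v_l$ is an element of $\cF$ composed with $u_{j_l}$. By symmetry we may order the times. By Lemma \ref{four} and (\ref{twou}), each of the four terms is $O(\br p^{-5/4}\br q^{-5/4})$. So the quadruples with $\max(p,q)>R$ contribute $O(R^{-1/4})$ to (\ref{wick}).

If $p,q\le R$, then (\ref{norm}) and (\ref{twou}) bound $\Cov(v_1v_2,v_3v_4)$ and the last two terms of $\kappa$ by $C_R\br b^{-m}$. These quadruples contribute $O(C_R/n)$. We let $n\to\infty$, then $R\to\infty$.
\end{proof}

\subsection{\bf Lacunary products and dispersive cocycles}

\

Fix a Lipschitz function $\phi:\R\to[0,1]$ with compact support, equal to 1 on $[-1,1]$. For the cocycle generated by $a$, put
$$Q_n(a)=\sup_{x\in\T^2,\ v\in\R^2\setminus\{0\}}\ \sum_{j=0}^{n-1}\phi(\ln\|A_j(x)v\|).$$
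This is subadditive in $n$, and continuous in $a$ for the uniform norm. So
$$Q(a)=\lim_n Q_n(a)/n=\inf_n Q_n(a)/n$$
is upper semicontinuous. We call $a$ \emph{dispersive} if $Q(a)=0$. By rescaling $v$, we then have, for every $R>0$,
\begin{equation}\label{disp}
\sup_{x\in\T^2,\ b\in\R}\#\{0\le j<n:\ b\le\ln\|A_j(x)e_1\|\le b+R\}=o(n).
\end{equation}

We obtain dispersive cocycles by a fibered Anosov--Katok construction, with conjugacies of the form used by Karaliolios, Xu and Zhou \cite{KXZ20}. Let $\Delta=\operatorname{diag}(2,\frac12)$ and let $r_\theta=\exp(2\pi\theta J)$ be the rotation of angle $2\pi\theta$. For $\theta\in\T^d$, put
$$\Lambda(\theta)=\Delta r_{\theta_1}\,\Delta r_{\theta_2}\cdots\Delta r_{\theta_d}.$$
The next lemma rests on the asymptotic independence of lacunary characters. For real cocycles over a rotation, this independence is used in \cite{CIL17} to obtain Gaussian limits.

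\begin{lem}\label{lacunary}
Let $\chi:\R\to[0,1]$ be Lipschitz with compact support, and let $\eps>0$. There are $d$ and $q$ with the following property. If $k_1,\dots,k_d\in\Z^2\setminus\{0\}$ satisfy $|k_i|\ge q\sum_{l<i}|k_l|$ for all $i$, then
$$\sup_{w\ne0}\int_{\T^2}\chi\big(\ln\|\Lambda(k_1\cdot x,\dots,k_d\cdot x)w\|\big)\,dx<\eps.$$
\end{lem}

\begin{proof}
First let $\theta$ be uniform on $\T^d$. Put $w_d=w$ and $w_{i-1}=\Delta r_{\theta_i}w_i$. Given $\theta_{i+1},\dots,\theta_d$, the direction of $r_{\theta_i}w_i$ is uniform. So the variables $\ln(\|w_{i-1}\|/\|w_i\|)$ are independent, with a common law which is bounded, not a point mass, and independent of $w$. Their sum is $\ln\|\Lambda(\theta)w\|-\ln\|w\|$. By the CLT for independent variables, we can fix $d$ such that
$$\sup_{w\ne0}\int_{\T^d}\chi(\ln\|\Lambda(\theta)w\|)\,d\theta<\eps/2.$$

If $p\in\Z^d$ and $0<\max|p_i|<q$, then $\sum p_ik_i\ne0$. Hence the law of $(k_1\cdot x,\dots,k_d\cdot x)$ tends weakly to the Haar measure of $\T^d$ as $q\to\infty$, uniformly in the choice of the $k_i$. The functions $\theta\mapsto\chi(\ln\|\Lambda(\theta)w\|)$, $w\neq0$, are bounded by 1 and have a common Lipschitz constant. So their integrals converge uniformly in $w$.
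\end{proof}

Fix a continuous nondecreasing function $\psi$ on $[0,\infty[$ with
\begin{equation}\label{psi}
1<\psi(t)\le(2+t)^{1/2},\qquad \lim_{t\to\infty}\psi(t)=\infty.
\end{equation}
Let $\mathcal B$ be the Banach space of maps $\T^2\to\mathfrak{sl}_2(\R)$ with a bounded holomorphic extension to $|\operatorname{Im}x|<1$, with the sup norm on this strip.

If $B:\T^2\to\SL_2(\R)$ has trigonometric polynomials as entries, then $a_B=(\omega\cdot\partial_xB)B^{-1}$ belongs to $\mathcal B$. It generates the cocycle
\begin{equation}\label{cob}
A_t(x)=B(x+t\omega)B(x)^{-1}.
\end{equation}
Let $\mathcal C$ be the set of those $a_B$ for which $\sup_x\|A_t(x)\|<\psi(t)$ for all $t\ge0$. Let $\mathcal A$ be its closure in $\mathcal B$. It is a complete metric space containing $0$. Since $\|g^{-1}\|=\|g\|$ in $\SL_2(\R)$, every $a\in\mathcal A$ satisfies
\begin{equation}\label{slow}
\|A_t(x)\|\le\psi(|t|),\qquad x\in\T^2,\ t\in\R.
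\end{equation}

\begin{prop}\label{generic}
The dispersive elements form a dense $G_\delta$ subset of $\mathcal A$.
\end{prop}

\begin{proof}
The sets $\{Q<\eps\}$ are open. By Baire's theorem, it suffices to approximate a given $a_B\in\mathcal C$ by elements of $\mathcal C$ with $Q<\eps$.

For $k\in\Z^2$, put $B'(x)=B(x)\Delta r_{k\cdot x}$. Then
$$a_{B'}=a_B+2\pi(k\cdot\omega)\,B\Delta J\Delta^{-1}B^{-1}.$$
The last matrix does not depend on $k$, so $a_{B'}\to a_B$ in $\mathcal B$ when $k\cdot\omega\to0$. The cocycle of $a_{B'}$ is bounded by $4\sup\|B\|^2$. This is less than $\psi(t)$ for $t\ge t_0$, with $t_0$ independent of $k$. On $[0,t_0]$ the strict bound by $\psi$ persists by continuity. Thus $a_{B'}\in\mathcal C$ when $|k\cdot\omega|$ is small enough. The convergents of $\omega_1/\omega_2$ give vectors $k$ with $|k|\to\infty$ and $k\cdot\omega\to0$.

Choose $\chi$ as in Lemma \ref{lacunary}, equal to 1 at all points within distance $\ln\sup\|B\|$ of the support of $\phi$. Let $d,q$ be given by that lemma. We repeat the previous step $d$ times, choosing successively $k_1,\dots,k_d$ with $|k_i|\ge q\sum_{l<i}|k_l|$. We get
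$$\tilde B(x)=B(x)\Lambda(k_1\cdot x,\dots,k_d\cdot x),$$
with $a_{\tilde B}\in\mathcal C$ as close to $a_B$ as we wish.

The functions $x\mapsto\phi(\ln\|\tilde B(x)w\|)$, $w\ne0$, form a bounded equicontinuous family. Their ergodic averages under the translation by $\omega$ therefore converge uniformly in $x$ and $w$. By (\ref{cob}), the choice of $\chi$ and Lemma \ref{lacunary},
\[
Q(a_{\tilde B})=\sup_{w\ne0}\int_{\T^2}\phi(\ln\|\tilde B(x)w\|)\,dx<\eps.\qedhere
\]
\end{proof}

\section{\bf CLT for parabolic flows}\label{sec2}

\subsection{\bf CLT and invariance principle for a dispersive cocycle}

\

For a smooth real function $f$ on $M$, put
$$C_t(x)=\int_Yf^0(x,y)\,f^0(\Phi_t(x,y))\,d\nu(y).$$
By (\ref{twou}) and the invariance of $\cN$ under $H$, we have $|C_t(x)|\le C_f\br t^{-m}$. So we can define
$$\sigma_F^2(f)=\sum_{p\in\Z}\int_{\T^2}C_p(x)\,dx,\qquad \sigma_\Phi^2(f)=\int_\R\int_{\T^2}C_t(x)\,dx\,dt.$$

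\begin{thm}\label{criterion}
Let $a$ be smooth and dispersive. Then every smooth $f$ with $\mu(f)=0$ satisfies the invariance principle for $F$ and for $\Phi$, with variances $\sigma_F^2(f)$ and $\sigma_\Phi^2(f)$. This holds under $\delta_x\times\nu$ for every $x\in\T^2$, and hence under $\mu$.

Each variance is positive for some real-analytic observable. More precisely, there is a real-analytic centered $\rho_0$ with $\sigma_\Phi^2(U\rho_0)>0$.
\end{thm}

\begin{proof}
The function $f-f^0$ depends only on $x$, and is smooth and centered. As $\omega$ is Diophantine, it is a smooth coboundary and its ergodic sums are bounded. So we may assume that $f=f^0$ and, after multiplying by a constant, that $f(x,\cdot)\in\cF$ for all $x$.

Fix $x$. Let $c:[0,1]\to[-1,1]$ be a step function, and put
$$X=n^{-1/2}\sum_{j=0}^{n-1}c(j/n)\,f(F^j(x,\cdot)).$$
Then
$$\E X^2=\sum_{p\in\Z}\ \frac1n\sum_{j:\ 0\le j,\,j+p<n}c\Big(\frac jn\Big)c\Big(\frac{j+p}n\Big)C_p(x+j\omega).$$
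The functions $C_p$ are continuous and $\sum_p\|C_p\|_\infty<\infty$. By unique ergodicity of the translation, $\E X^2\to\sigma^2_F(f)\int_0^1c^2$. By Proposition \ref{gauss} below, $X$ converges in law to a centered normal variable with this variance. By the Cram\'er--Wold device, the finite dimensional distributions converge to those of the required Brownian motion.

Tightness follows from Kolmogorov's criterion, since (\ref{L4}) gives
$$\E|S_jf(x,\cdot)-S_lf(x,\cdot)|^4\le C|j-l|^2.$$

For the flow, apply this result to $f^\sharp=\int_0^1f\circ\Phi_t\,dt$. We have $\int_0^Tf\circ\Phi_t\,dt=S_{[T]}f^\sharp+O(1)$ and $\sigma_F^2(f^\sharp)=\sigma^2_\Phi(f)$.

It remains to find $\rho_0$. Let $g_0$ be a nonconstant real-analytic function on $Y$, for instance a Laplace eigenfunction for an analytic metric. The function $g=Ug_0$ is centered, and it is not zero because $(u_t)$ is ergodic. The correlation $\gamma(t)=\int g\cdot (g\circ\Phi_t)\,d\mu$ is even, continuous and integrable, with $\gamma(0)>0$. So its Fourier transform is continuous and not identically zero. For $k\in\Z^2$,
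$$\sigma_\Phi^2\big(g\cos(2\pi k\cdot x)\big)+\sigma_\Phi^2\big(g\sin(2\pi k\cdot x)\big)=\int_\R\gamma(t)\cos(2\pi t\,k\cdot\omega)\,dt .$$
The numbers $k\cdot\omega$, $k\ne0$, are dense in $\R$. Hence one of the two variances is positive for some $k\ne0$. Accordingly, we take $\rho_0=g_0\cos(2\pi k\cdot x)$ or $\rho_0=g_0\sin(2\pi k\cdot x)$.

The same identity holds for $\sigma_F^2$, with a sum over $t\in\Z$ in place of the integral. This gives an analytic observable with $\sigma_F^2>0$.
\end{proof}

The following proposition is the main step. Its proof ends with the classical Lindeberg--L\'evy argument for martingales, with averages along a subgroup of $H$ in place of conditional expectations.

\begin{prop}\label{gauss}
Let $a$ be smooth and dispersive. Let $f$ be smooth, with $f(x,\cdot)\in\cF$ for every $x$. For $x\in\T^2$ and $c_0,\dots,c_{n-1}\in[-1,1]$, put $X=n^{-1/2}\sum_{j=0}^{n-1}c_jf(F^j(x,\cdot))$. Then, for each $\theta\in\R$,
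$$\E e^{i\theta X}-e^{-\theta^2\E X^2/2}\longrightarrow0\qquad(n\to\infty),$$
uniformly in $x$ and in $(c_j)$.
\end{prop}

\begin{proof}
Write $x_j=x+j\omega$, $A_j=A_j(x)$ and $f_j(y)=c_jf(x_j,A_jy)$. Then $f_j\in\cF$, and $X=n^{-1/2}\sum f_j\circ u_j$ is admissible.

Fix an integer $K\ge1$ and a number $R\ge1$, and let $n\ge K$. Constants may depend on $a,f,\theta$, but not on $K,R,n,x,(c_j)$. We denote by $\eta(R)$ any quantity which depends only on $R,a,f,\theta$ and tends to 0 as $R\to\infty$. The symbol $o(1)$ refers to $n\to\infty$ with $K,R$ fixed, and is uniform in $x$ and $(c_j)$.

\vskip 2mm
1) {\it Sorting the times.}
Let $E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\in\operatorname{Lie}(H)$, $h_s=e^{sE}$ and $E_j=A_jEA_j^{-1}$. For $z\in\R^2$ we have $E_jz=\det(A_je_1,z)\,A_je_1$. Therefore
\begin{equation}\label{level}
A_jh_s=e^{sE_j}A_j,\qquad\|E_j\|=e^{\ell_j},\quad\text{where }\ell_j=2\ln\|A_je_1\|.
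\end{equation}
List the times $0\le j<n$ in nondecreasing order of $\ell_j$. Cut the list into $K$ nonempty consecutive parts $J_1,\dots,J_K$, each with at most $2n/K$ elements. Put
$$b_k=\min_{j\in J_k}\ell_j,\qquad I_k=\{j\in J_k:\ \ell_j\ge b_k+3R\},$$
$$X_k=n^{-1/2}\sum_{j\in I_k}f_j\circ u_j,\qquad \sigma_k^2=\E X_k^2,\qquad\Sigma_k=X_1+\dots+X_k,\quad\Sigma_0=0.$$
By (\ref{disp}), only $o(n)$ times have been discarded. So (\ref{L4}) gives
\begin{equation}\label{sizes}
\|X-\Sigma_K\|_2=o(1),\qquad\|X_k\|_4\le CK^{-1/2},\qquad\|\Sigma_k\|_2\le C.
\end{equation}

Now fix $k$, and put
$$\lambda=e^{-b_k-R},\qquad \cM v=\frac1\lambda\int_0^\lambda v\circ h_s\,ds.$$
For $v,v'\in L^2(\nu)$, average the identity $\E(vv')=\E((v\circ h_s)(v'\circ h_s))$ over $s\in[0,\lambda]$. This gives
\begin{equation}\label{decouple}
|\E(vv')|\le\|v\|_2\,\|\cM v'\|_2+\sup_{0\le s\le\lambda}\|v\circ h_s-v\|_2\,\|v'\|_2 .
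\end{equation}

\vskip 2mm
2) {\it The lower groups are almost invariant.}
Let $j\in I_1\cup\dots\cup I_{k-1}$ and $0\le s\le\lambda$. Then $\ell_j\le b_k$, so $\|sE_j\|\le e^{-R}$. The function $f$ is smooth and the derivatives in $\cN$ commute with $H$. Hence (\ref{level}) gives $\cN(f_j\circ h_s-f_j)\le Ce^{-R}$. Thus $\Sigma_{k-1}\circ h_s-\Sigma_{k-1}$ is $Ce^{-R}$ times an admissible sum, and by (\ref{L4})
\begin{equation}\label{lower}
\sup_{0\le s\le\lambda}\|\Sigma_{k-1}\circ h_s-\Sigma_{k-1}\|_2\le Ce^{-R}.
\end{equation}

\vskip 2mm
3) {\it The $k$-th group is averaged out.}
Let $\gamma_k(s)=\E((X_k\circ h_s)X_k)$. We have $|\gamma_k|\le C$, and we claim that
\begin{equation}\label{gam}
|\gamma_k(s)|\le\eta(R)\quad\text{for }|s|\ge\lambda e^{-R}.
\end{equation}
Indeed, $n\gamma_k(s)$ is the sum over $j,l\in I_k$ of
$$\E\big((f_j\circ h_s\circ u_j)(f_l\circ u_l)\big)=c_jc_l\int_Yf(x_j,g_{jl}\,y)\,f(x_l,y)\,d\nu(y),$$
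where $g_{jl}=e^{sE_j}\cdot A_jA_l^{-1}u_{j-l}$. By (\ref{twou}), each term is $O(\br{j-l}^{-m})$. So, given $p\ge1$, the pairs with $|j-l|>p$ contribute $O(1/p)$ to $\gamma_k(s)$.

If $|j-l|\le p$, the cocycle identity shows that $A_jA_l^{-1}u_{j-l}$ lies in a compact set depending only on $p$ and $a$. On the other hand, $e^{sE_j}=I+sE_j$ and $\|sE_j\|\ge e^R$. Hence $g_{jl}\to\infty$ uniformly as $R\to\infty$. The functions $f(x,\cdot)$ are centered and form a compact subset of $L^2(\nu)$. By Howe--Moore, for fixed $p$, the contribution of these pairs tends to 0 uniformly as $R\to\infty$. This proves (\ref{gam}).

The pairs with $|s-s'|<\lambda e^{-R}$ fill a proportion at most $2e^{-R}$ of the square $[0,\lambda]^2$. Therefore
\begin{equation}\label{up1}
\|\cM X_k\|_2^2=\frac1{\lambda^2}\int_0^\lambda\!\!\int_0^\lambda\gamma_k(s-s')\,ds\,ds'\le\eta(R).
\end{equation}
Applying (\ref{wick}) to the admissible sums $X_k\circ h_s$ and $X_k\circ h_{s'}$, we also get
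\begin{equation}\label{up2}
\|\cM(X_k^2-\sigma_k^2)\|_2^2\le\frac2{\lambda^2}\int_0^\lambda\!\!\int_0^\lambda\gamma_k(s-s')^2\,ds\,ds'+\delta_n\le\eta(R)+o(1).
\end{equation}

\vskip 2mm
4) {\it Conclusion.}
Apply (\ref{decouple}) with $v=e^{i\theta\Sigma_{k-1}}$ or $v=\Sigma_{k-1}$. From (\ref{sizes}), (\ref{lower}), (\ref{up1}) and (\ref{up2}) we get
\begin{equation}\label{mart}
\big|\E(e^{i\theta\Sigma_{k-1}}X_k)\big|+\big|\E(e^{i\theta\Sigma_{k-1}}(X_k^2-\sigma_k^2))\big|+\big|\E(\Sigma_{k-1}X_k)\big|\le\eta(R)+o(1).
\end{equation}
Expand $e^{i\theta X_k}$ to the second order. Since $\E|X_k|^3\le CK^{-3/2}$ and $\sigma_k^4\le CK^{-2}$, we obtain
$$\big|\E e^{i\theta\Sigma_k}-e^{-\theta^2\sigma_k^2/2}\,\E e^{i\theta\Sigma_{k-1}}\big|\le CK^{-3/2}+\eta(R)+o(1).$$
Iterating this for $k=1,\dots,K$ gives
$$\Big|\E e^{i\theta\Sigma_K}-\exp\Big(-\frac{\theta^2}2\sum_{k=1}^K\sigma_k^2\Big)\Big|\le CK^{-1/2}+K\eta(R)+o(1).$$
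The last term of (\ref{mart}) gives $|\E\Sigma_K^2-\sum_k\sigma_k^2|\le K\eta(R)+o(1)$. By (\ref{sizes}), it follows that
$$\big|\E e^{i\theta X}-e^{-\theta^2\E X^2/2}\big|\le CK^{-1/2}+K\eta(R)+o(1).$$
We let $n\to\infty$, then $R\to\infty$, and finally $K\to\infty$.
\end{proof}

\subsection{\bf Application to perturbations of the unipotent flow}

\

We now take $a$ in the set $\mathcal A$. For unique ergodicity we use the familiar category argument in a closure of coboundaries (cf.\ \cite{GlWe79}).

\begin{thm}\label{main}
Let $\omega$ be Diophantine and let $\psi$ satisfy (\ref{psi}). For all $a$ in a dense $G_\delta$ subset of $\mathcal A$, and in particular for some $a$ of arbitrarily small norm in $\mathcal B$, the real-analytic volume preserving flow (\ref{flow}) and its time-one map $F$ have the following properties.

a) $C^{-1}(1+t^2)\le\|D_z\Phi_t\|\le C(1+t^2)$ for all $z\in M$ and $t\in\R$.

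b) They are minimal and uniquely ergodic.

c) They satisfy the classical CLT. Every smooth centered observable satisfies the invariance principle, and the variance is positive on an open dense set of such observables.
\end{thm}

\begin{proof}
a) This holds for every $a\in\mathcal A$. Use the frame on $M$ given by $\partial_{x_1},\partial_{x_2}$ and a basis of $\operatorname{Lie}(G)$. The derivative $D\Phi_t$ sends $W\in\operatorname{Lie}(G)$ to $\Ad(A_tu_t)W$. By (\ref{psi}) and (\ref{slow}), the block diagonal matrix $A_tu_t$ and its inverse have norm $O(\br t)$. So this part of the derivative is $O(\br t^2)$.

The vector $\partial_{x_i}$ is sent to $\partial_{x_i}+(\partial_{x_i}A_t)A_t^{-1}$, and
$$(\partial_{x_i}A_t)A_t^{-1}(x)=\int_0^t\Ad\big(A_{t-s}(x+s\omega)\big)\,\partial_{x_i}a(x+s\omega)\,ds .$$
This is $O(|t|\,\psi(|t|)^2)=O(\br t^2)$. For the lower bound, note that on $\operatorname{Lie}(L)$ the derivative is $\Ad(u_t)$, whose norm is of order $1+t^2$.

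b) Let $(\varphi_i)$ be a dense sequence in $C(M)$. The set of $a\in\mathcal A$ for which $F_a$ is uniquely ergodic is
$$\bigcap_{i,q\ge1}\ \bigcup_{n\ge1}\Big\{a:\ \Big\|\frac1n\sum_{j=0}^{n-1}\varphi_i\circ F_a^j-\mu(\varphi_i)\Big\|_\infty<\frac1q\Big\},$$
which is a $G_\delta$ set. For $a=a_B$, the map $(x,y)\mapsto(x,B(x)y)$ conjugates $F_0$ to $F_a$. By Lemma \ref{ue} in the appendix, $F_0$ is uniquely ergodic. So this $G_\delta$ set contains $\mathcal C$ and is dense.

The unique invariant measure $\mu$ has full support, so $F$ is then minimal. Both properties pass from $F$ to the flow.

c) Intersect the set found in b) with that of Proposition \ref{generic}, and apply Theorem \ref{criterion}. The functions $\sigma_F$ and $\sigma_\Phi$ are continuous seminorms on the space of smooth centered functions, and they are not identically zero. Their kernels are therefore closed proper subspaces.
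\end{proof}

{\it Remarks}: 1) By a), $M$ is covered by $O((T^2/\eps)^{\dim M})$ Bowen balls of radius $\eps\le1$ and length $T\ge1$. Thus the orbit complexity is polynomial, and in particular the topological entropy is zero.

2) The bound $\psi$ on the cocycle may tend to infinity as slowly as we wish. A bounded cocycle, on the other hand, is never dispersive.

\subsection{\bf Application to a mixing time change}

\

The flow $\Phi$ has a linear flow on $\T^2$ as a factor, so it is not mixing. A time change removes this factor. The mechanism is shearing, as in Marcus \cite{Marc77}, in the form of the integration by parts of Forni and Ulcigrai \cite{FoUl12}. In our case the lower bound for the shear comes from the CLT itself.

Take $a$ dispersive and as in Theorem \ref{main}, and $\rho_0$ as in Theorem \ref{criterion}. Put $\rho=1+\delta\rho_0$, where $0<\delta<1/\|\rho_0\|_\infty$. Let $(\Psi_t)$ be the flow of $\tilde V=V_a/\rho$. It is real-analytic and preserves the analytic probability measure $\rho\mu$.

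\begin{thm}\label{mixing}
The flow $\Psi$ is minimal, uniquely ergodic and mixing, and $\|D\Psi_t\|\le C\br t^3$. It satisfies the classical CLT. Every smooth $f$ with $\mu(\rho f)=0$ satisfies the invariance principle under $\rho\mu$, with variance $\sigma_\Phi^2(\rho f)$.
\end{thm}

\begin{proof}
Minimality and unique ergodicity are preserved by time changes. We have $\Psi_t(z)=\Phi_{s(t,z)}(z)$, where
\begin{equation}\label{clock}
\int_0^{s(t,z)}\rho(\Phi_rz)\,dr=t.
\end{equation}
Differentiating in $z$ and using Theorem \ref{main} a), we get $\|d_zs\|=O(\br t^3)$. This gives the bound on $D\Psi_t$.

\vskip 2mm
{\it Invariance principle.}
First, the invariance principle for $\Phi$ also holds under $\rho\mu$, by the argument of \cite{Ea76}. Indeed, replacing $z$ by $F^jz$ changes the rescaled path by $O(j/\sqrt T)$. So, when we integrate a bounded Lipschitz function of the path, we may replace the density $\rho$ by $S_q\rho/q$, with an error $O(q/\sqrt T)$. This density tends uniformly to 1 as $q\to\infty$.

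Next,
$$\int_0^tf\circ\Psi_r\,dr=\int_0^{s(t,\cdot)}(\rho f)\circ\Phi_r\,dr.$$
By unique ergodicity, $\sup_{0\le t\le T}|s(t,z)-t|=o(T)$, uniformly in $z$. The rescaled paths for $\Phi$ are tight in $C([0,2])$. So this change of time modifies them by a quantity which tends to 0 in probability. This proves the invariance principle for $\Psi$, under $\rho\mu$ and also under $\mu$. For $f=U\rho/\rho$, the variance is $\delta^2\sigma_\Phi^2(U\rho_0)>0$.

\vskip 2mm
{\it Mixing.}
Put $w_t=\int_0^{s(t,\cdot)}(U\rho)\circ\Phi_r\,dr$. We have just seen that, under $\mu$, $w_t/\sqrt t$ tends in law to a non-degenerate normal variable $\xi$. The field $U$ commutes with $\Phi$ and preserves $\mu$. By (\ref{clock}), $Us=-w_t/(\rho\circ\Psi_t)$. Hence, for smooth $f$,
\begin{gather}
U(f\circ\Psi_t)=(Uf)\circ\Psi_t-w_t\cdot\big((\tilde Vf)\circ\Psi_t\big),\label{shear}\\
Uw_t=\int_0^{s(t,\cdot)}(U^2\rho)\circ\Phi_r\,dr-w_t\cdot\Big(\frac{U\rho}\rho\circ\Psi_t\Big).\nonumber
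\end{gather}
Since $U\rho$ and $U^2\rho$ are centered, unique ergodicity gives $\|Uw_t\|_\infty=o(t)$.

Fix $\eps>0$ and put $\beta_t=w_t/(w_t^2+\eps^2t)$. Then $|\beta_t|\le1/(\eps\sqrt t)$ and $|U\beta_t|\le|Uw_t|/(\eps^2t)$, so both tend uniformly to 0. For smooth $g$, (\ref{shear}) and an integration by parts give
\begin{multline*}
\int\beta_tw_t\,\big((\tilde Vf)\circ\Psi_t\big)\,g\,d\mu\\
=\int\beta_t\,g\,\big((Uf)\circ\Psi_t\big)\,d\mu+\int (f\circ\Psi_t)\,U(\beta_tg)\,d\mu\longrightarrow0.
\end{multline*}
Moreover, $1-\beta_tw_t=\eps^2/(w_t^2/t+\eps^2)$ is positive. Its integral tends to the expectation of $\eps^2/(\xi^2+\eps^2)$, which tends to 0 with $\eps$. Therefore
$$\int\big((\tilde Vf)\circ\Psi_t\big)\,g\,d\mu\longrightarrow0$$
for all smooth $f$ and $g$, and we may replace $g$ by $\rho g$. By ergodicity, the functions $\tilde Vf$ are dense among the centered functions of $L^2(\rho\mu)$. So $\Psi$ is mixing.
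\end{proof}

\section{\bf Appendix}

\subsection{\bf Unique ergodicity of the unperturbed map}

\

This is the only place where the choice of $\Gamma$ and the primality of $N$ are used. The algebraic fact in the proof is known (cf.\ \cite{GaGi09}), and we include the short argument.

\begin{lem}\label{ue}
The map $F_0(x,y)=(x+\omega,u_1y)$ is uniquely ergodic.
\end{lem}

\begin{proof}
By Ratner's theorem \cite{Ra91}, an orbit $(u_tg\Gamma)_{t\ge0}$ is equidistributed for the homogeneous probability measure on its closure $gS\Gamma/\Gamma$. Here $S$ is a closed connected subgroup containing all the $g^{-1}u_tg$. By \cite[Prop.~3.2]{Sh91}, $S=\mathbf S(\R)^0$, where $\mathbf S$ is the smallest algebraic $\Q$-subgroup of $\SL_1(\mathcal D)$ containing these elements.

The group $\mathbf S$ is connected and is not a torus. It is reductive, because $\mathcal D$ has no nonzero nilpotent element. A maximal $\Q$-torus $\mathbf T$ of $\mathbf S$ is nontrivial, and lies in the norm one torus $\mathbf T'$ of a subfield of $\mathcal D$ of degree $N$. The Galois group permutes transitively the $N$ eigenvalue characters $\chi_1,\dots,\chi_N$ of $\mathbf T'$. As $N$ is prime, some element acts as an $N$-cycle, and this cycle acts irreducibly on the rational span of the characters of $\mathbf T'$. Hence $\mathbf T=\mathbf T'$.

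Write $i\sim j$ if $i=j$ or $\chi_i/\chi_j$ is a root of $\mathbf S$. This is an equivalence relation, invariant under the cycle and different from equality. Since $N$ is prime, it has a single class. Thus $S=G$, and the flow $(u_t)$ is uniquely ergodic.

If $\nu'$ is a $u_1$-invariant probability measure, then $\int_0^1(u_t)_*\nu'\,dt=\nu$. Since $\nu$ is ergodic for $u_1$, this forces $\nu'=\nu$. So an $F_0$-invariant probability measure is a joining of an ergodic translation with the mixing map $(u_1,\nu)$. These two systems are disjoint \cite{Fu67}, so the measure is $\mu$.
\end{proof}

\subsection{\bf A remark on slower growth}

\

By (\ref{L4}), the maps of Theorem \ref{main} satisfy $\|S_nf\|_2=O(\sqrt n)$ for every smooth centered $f$. Under this bound, a nonzero variance forces at least polynomial growth in some $C^r$ norm.

\begin{prop}
Let $F$ be a smooth volume preserving diffeomorphism of a closed manifold. Assume that $\|S_ng\|_2=O(\sqrt n)$ for every smooth centered $g$, and put $\bar\sigma(g)=\limsup_n\|S_ng\|_2/\sqrt n$. If $\bar\sigma(f)>0$ for a smooth centered $f$, then there are $r$ and $c>0$ such that
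$$\max_{0\le j<n}\|f\circ F^j\|_{C^r}\ge c\sqrt n\qquad\text{for all }n\ge1.$$
\end{prop}

\begin{proof}
By the Banach--Steinhaus theorem, there is a Sobolev norm of integer order $s$ such that $\bar\sigma(g)\le C\|g\|_{H^s}$ for all smooth centered $g$. The function $g_n=S_nf/n$ differs from $f$ by a smooth coboundary. By interpolation,
$$\bar\sigma(f)^2=\bar\sigma(g_n)^2\le C\|g_n\|_2\,\|g_n\|_{H^{2s}}\le Cn^{-1/2}\max_{0\le j<n}\|f\circ F^j\|_{C^{2s}}.$$
We take $r=2s$.
\end{proof}

\end{document}
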